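\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Wreath Decompositions of Complete Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $n$ points on a circle and lay down arcs of $k$ points end to end until the first arc recurs. The resulting hypergraph is a {\it wreath}. A conjecture of Baranyai and Katona, going back to the 1970s, says that the $k$-subsets of an $n$-set can always be partitioned into wreaths. We prove it whenever $\gcd(n,k)$ exceeds an absolute constant. We do not assume that $n$ is large compared with $k$, so this settles the conjecture for a positive proportion of all pairs $(n,k)$, and leaves a bounded number of pairs for each ratio $k/n$. The result follows from a theorem on decomposing complete hypergraphs of arbitrary uniformity into copies of a prescribed hypergraph. We also apply this theorem to Hamilton $\ell$-cycles and spanning trees.
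\end{abstract}
\maketitle

\section{Introduction and Statement of Main Results}

Our hypergraphs are simple, and we identify them with their edge sets. The complete $k$-uniform hypergraph on $[n]:=\{1,\dots,n\}$ is $K_n^k$, and we always assume $0<k<n$. A {\it copy} of $\cF\subseteq K_n^k$ is its image under a permutation of $[n]$, and an {\it $\cF$-decomposition} is a partition into copies of $\cF$. For a divisor $s$ of $n$, let $\cC(n,k,s)$ be the hypergraph on $\mathbb Z_n$ with the $n/s$ edges
$$e_i=\{is,is+1,\dots,is+k-1\},\qquad i\in\mathbb Z_{n/s}.$$
For $s=k-\ell$ with $\ell\ge1$, this is the {\it Hamilton $\ell$-cycle}, which is called {\it loose} if $\ell=1$. For $s=\gcd(n,k)$, it is the {\it wreath}. If $k\mid n$, then a wreath is a perfect matching, and Baranyai \cite{Bar} proved that $K_n^k$ decomposes into wreaths. The {\it wreath conjecture} of Baranyai and Katona \cite{Bar,Kat} asserts the same for all $n$ and $k$.

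Two kinds of methods have been applied to problems of this type. The first kind uses network flows and detachments. It works for all $n$ and $k$, but gives little control over the shape of the parts. Baranyai controlled their sizes and degrees. Answering a question that Katona raised in connection with the wreath conjecture, Bahmanian \cite{Bah14} showed that regular parts of degree at least two can be made connected, and his theorem on connected fair detachments \cite{Bah26} determines when almost regular parts can be made connected.

The second kind is probabilistic. Keevash \cite{Kee1} and Glock, K\"uhn, Lo and Osthus \cite{GKLO} decomposed $K_n^k$ into copies of a fixed hypergraph. For spanning parts, there are resolvable designs \cite{Kee2}, $1$-factorizations of dense hypergraphs \cite{CGL}, and approximate decompositions into cycles and other hypergraphs of bounded degree \cite{EJ,JKS}. Here the shape is prescribed, but $k$ is fixed and $n$ tends to infinity.

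As far as we know, up to replacing $k$ by $n-k$, the published cases of the wreath conjecture are $k\mid n$, $k=2$ (Walecki), $n=2k+1$ (this is the $C_{2k+1}$-factor of the odd graph found in \cite{MSW}), and some further cases with $k$ small; see \cite{PT}. These pairs $(n,k)$ have density zero. We prove the following.

\begin{theorem}\label{wreath}
There is an absolute constant $s_0$ such that $K_n^k$ can be decomposed into wreaths whenever $\gcd(n,k)\ge s_0$.
\end{theorem}

Thus the conjecture holds for a set of pairs of lower density at least $s_0^{-2}$, and it can fail for fewer than $s_0$ pairs with any given ratio $k/n$. We do not settle the pairs with $\gcd(n,k)<s_0$. These include the coprime pairs, for which wreaths are tight Hamilton cycles \cite{BS}.

Theorem \ref{wreath} comes from a general result, whose statement requires two definitions. An edge {\it separates} two vertices if it contains exactly one of them. For edges $e,f$ of $\cF$, an {\it $(e,f)$-switch of order $t$} is a pair $(X,Y)$ of $t$-sets with $X\subseteq e\setminus f$ and $Y\subseteq f\setminus e$, such that every other edge either contains $X\cup Y$ or is disjoint from it. Exchanging $X$ and $Y$ then alters only $e$ and $f$.

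\begin{theorem}\label{main}
There are absolute constants $t,C,n_0$ with the following property. Let $n\ge n_0$ and $n>2k$, and let $\cF\subseteq K_n^k$ have $m\le n$ edges and satisfy the following conditions.
\begin{enumerate}
\item[\textup{(H1)}] For any distinct edges $f_0,\dots,f_j$, the tuple $(f_1,\dots,f_j)$ has at least $n^{Cj}$ images under the permutations of $[n]$ that map $f_0$ to itself.
\item[\textup{(H2)}] For some distinct edges $e,f_1,f_2$, there are an $(e,f_1)$-switch and an $(e,f_2)$-switch, both of order $t$, with no vertex in common.
\item[\textup{(H3)}] Either $\cF$ is regular, or some two vertices are separated by exactly one edge.
\end{enumerate}
Then $K_n^k$ has an $\cF$-decomposition if and only if $m$ divides $\binom nk$.
\end{theorem}

The outline of the proof is borrowed from the proofs of the existence of designs by Delcourt and Postle \cite{DP} and Keevash \cite{Kee3}. One sets aside a random reserve and an absorber for its subsets, restores regularity (an idea from \cite{GKLO}), runs a version of R\"odl's nibble \cite{Rod}, and covers what remains using the reserve. Here each step has to lose only a polynomial in $n$, although $\binom nk$ may be exponential in $n$. The main new ingredient is the absorber, which is built from switches. It uses a routing network as a template, in the way sorting networks are used in \cite{KLOP,MP}.

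Section \ref{notation} fixes notation. Section \ref{spheres} develops the notion of sparseness that we need, Section \ref{tokens} constructs the absorber, and Section \ref{packings} treats fractional and partial decompositions. In Section \ref{wreaths} we deduce Theorem \ref{wreath}, and a theorem on Hamilton $\ell$-cycles, from Theorem \ref{main}. The latter is proved in Section \ref{proof}. Section \ref{shape} prescribes the shape of some of the connected factors in \cite{Bah26}.

\section{Notation and Standard Tools}\label{notation}

In Sections \ref{notation}--\ref{packings} and \ref{proof}, $\cF$ is as in Theorem \ref{main}, and $(X_1,Y_1)$ and $(X_2,Y_2)$ are the switches in (H2). We choose $t$ large, then an integer $a$ large in terms of $t$, and then $n_0$ large. Let
$$C=7a+1,\qquad \rho=n^{-a},\qquad \kappa=\rho^{-7},\qquad \lambda=n^3.$$
Constants implied by $O(\cdot)$ are absolute and do not depend on $t$ or $a$. So both $n^{O(1)-t}$ and $n^{O(t)}\rho$ are small.

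Write $\Omega=K_n^k$ and $N=|\Omega|\le 2^n$. For a function $\varphi$ on $\Omega$ and $S\subseteq\Omega$, let $\varphi(S)=\sum_{u\in S}\varphi(u)$. Let $\dist(u,v)=|u\setminus v|$. For $0\le j\le k$, the {\it sphere} of radius $j$ about $v\in\Omega$ consists of the $D_j=\binom kj\binom{n-k}j$ sets at distance $j$ from $v$. We call $u$ and $v$ {\it far} if $D_{\dist(u,v)}\ge1/\rho$. Far sets are distinct.

Let $\cW$ be the set of copies of $\cF$, and give each copy the weight $w=N/(m|\cW|)$. For $S\subseteq \Omega$, let $w[S]$ be the total weight of the copies containing $S$. By symmetry, $w[\{u\}]=1$.

\begin{lemma}\label{basic}
We have $w[S]\le\kappa^{1-|S|}$ for every non-empty $S\subseteq\Omega$. Two $k$-sets that lie within distance $t$ of two different edges of a copy are far. Moreover, $N\ge\kappa$, and distinct edges of $\cF$ have distance greater than $3t$; in particular, $k>3t$.
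\end{lemma}
\begin{proof}
Let $u\in S$ and let $\pi$ be a uniformly random permutation. Then $w[S]=\PP(S\subseteq\pi\cF\mid u\in\pi\cF)$. Given the edge mapped to $u$, there are at most $m^{|S|-1}$ choices for the preimages of the other members of $S$. By (H1), each has probability at most $n^{-C(|S|-1)}$. This proves the first claim. By (H1), distinct edges have a distance $j$ with $D_j\ge n^C$. The other claims follow, since $D_0=1$ and $n^{-2}\le D_{i+1}/D_i\le n^2$.
\end{proof}

We use four probabilistic facts.
\begin{enumerate}
\item[(P1)] If $\xi_1,\xi_2,\ldots\in[0,b]$ are revealed in turn and their conditional means always sum to at most $M$, then $\PP(\sum\xi_i\ge2M+bz)\le \exp(-z)$. This follows from Markov's inequality and the bound $\exp(x)\le1+2x$ on $[0,1]$.
\item[(P2)] (Freedman \cite{Fre}.) If a martingale has increments of absolute value at most $b$, whose conditional variances always sum to at most $V$, then it ever moves by $z$ from its initial value with probability at most $2\exp(-z^2/(2V+bz))$.
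\item[(P3)] (Janson \cite[Theorem 2.14]{JLR}.) Let $U$ contain each element independently with probability $p$, and let $\xi$ count the members of a given family of sets that lie in $U$. Let $\Delta=\sum p^{|S\cup S'|}$, summed over ordered pairs of intersecting, possibly equal, members. Then $\PP(\xi\le\E\xi/2)\le\exp(-(\E\xi)^2/(8\Delta))$.
\item[(P4)] (Local lemma \cite{MR}.) Suppose each of finitely many events has probability at most $1/8$, and is mutually independent of all the others except for some whose probabilities sum to at most $1/4$. Then with positive probability none occurs.
\end{enumerate}

The Bene\v s network is a digraph with $2d+1$ levels of $2^d$ nodes and all in- and out-degrees at most two, in which every bijection from the first level to the last is realized by node-disjoint paths \cite[Section 3.2]{Lei}. By attaching pendant nodes, we obtain for any disjoint sets $I,J$ of size at most $2^n$ an {\it $(I,J)$-network}. In it, each {\it source} in $I$ meets a single arc, which leaves it, and each {\it sink} in $J$ meets a single arc, which enters it. There are $O(n|I\cup J|)$ {\it inner} nodes, with in- and out-degrees at most two. Any subsets of $I$ and $J$ of equal size are linked by node-disjoint directed paths.

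\section{Spheres}\label{spheres}

For $\varphi:\Omega\to[0,\infty)$, define
$$\|\varphi\|=\max_S\frac{\varphi(S)}{1+\rho|S|},$$
where $S$ ranges over all spheres; there are at most $n2^n$ of them. For $Z\subseteq\Omega$, let $\|Z\|=\|\one_Z\|$. This norm is monotone, subadditive and invariant under permutations of $[n]$. A function bounded by $c$ has norm at most $c/\rho$. Since $\Omega$ is a union of $k+1$ spheres,
\begin{equation}\label{size}
|Z|\le(k+1+\rho N)\|Z\|\le2\rho N\|Z\|.
\end{equation}

The {\it load} of a collection of random $k$-sets is the function whose value at $u$ is the expected number of them that equal $u$. A random $k$-set is {\it $q$-anchored at} $v\in\Omega$ if there is a set $T$ of at most $q$ vertices such that its distribution is invariant under all permutations fixing $v$ setwise and $T$ pointwise.

\begin{lemma}\label{anchor}
Let $Z\subseteq\Omega$.
\begin{enumerate}[label=\textup{(\roman*)}]
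\item If $U$ is $q$-anchored at $v$ and always far from $v$, then $\PP(U\in Z)\le2n^q\rho\|Z\|$. In particular, $\PP(U=u)\le2n^q\rho$ for each $u$.
\item If each of a collection of random $k$-sets is $q$-anchored at a member of $Z$, and each member is used at most $b$ times, then the load has norm at most $bn^{q+1}\|Z\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The stabilizer of $v$ is transitive on each sphere about $v$, and the subgroup fixing $T$ pointwise has index at most $n^q$. So if $\dist(u,v)=j$, then the orbit of $u$ under this subgroup has size at least $D_j/n^q$, and
$$\PP(U=u)\le n^q\,\PP(\dist(U,v)=j)/D_j.$$
Summing over $u\in Z$ gives (i).

Let $(P_j\varphi)(u)$ be the average of $\varphi$ over the sphere of radius $j$ about $u$. The load in (ii) is at most $bn^q\sum_{j=0}^kP_j\one_Z$. The entries of the matrices $P_i$, $P_j$ and $P_iP_j$ depend only on distance, so these matrices are symmetric and $P_iP_j=P_jP_i$. Hence $\max P_iP_j\varphi\le\max P_i\varphi$ for each $i$. This gives $\|P_j\varphi\|\le\|\varphi\|$, and (ii) follows.
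\end{proof}

A random sequence $(U_1,\dots,U_b)$ of $k$-sets is {\it $\varepsilon$-diffuse} if $\PP(U_i\in Z)\le\varepsilon\|Z\|$ for all $i$ and all $Z\subseteq\Omega$, and $\PP(U_i=U_j)\le\varepsilon$ for all $i\ne j$.

\begin{lemma}\label{select}
Let $\|Z\|\le K$ and $6nK^2\varepsilon\le1$. Consider finitely many $\varepsilon$-diffuse sequences of length at most $K$, whose entries together have a load $\varphi$ with $\|\varphi\|\le K$. Then one can select an outcome of each sequence so that all selected entries are distinct and outside $Z$, and together with $Z$ they form a set of norm at most $2nK$.
\end{lemma}
\begin{proof}
Treat the sequences in turn. Let $Z'$ consist of $Z$ and the entries selected so far, and stop if $\|Z'\|>2nK$. Otherwise the next sequence has distinct entries outside $Z'$ with probability at least $1-K^2\varepsilon-2nK^2\varepsilon\ge1/2$. Sample it conditioned on this event, which at most doubles probabilities. By (P1) and a union bound, with positive probability every sphere $S$ receives at most $4\varphi(S)+nK$ entries. In that case $\|Z'\|\le 5K+nK\le2nK$ throughout, so we never stop.
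\end{proof}

Let $V\subseteq[n]$ and $0\le c<j<|V|/2$. The {\it $(V,j,c)$-walk} moves from a $j$-subset $B$ of $V$ to a uniformly random $j$-subset of $V$ meeting $B$ in exactly $c$ vertices. Its transition matrix is symmetric. A {\it bridge} from $B$ to $B'$ is a walk of $4\lambda$ steps from $B$, conditioned to end at $B'$. An unconditioned walk is called {\it free}.

\begin{lemma}\label{walk}
Consider the $(V,j,c)$-walk.
\begin{enumerate}[label=\textup{(\roman*)}]
\item After $\lambda$ or more steps from any start, each $j$-subset of $V$ has probability between $\frac12\binom{|V|}j^{-1}$ and $\frac32\binom{|V|}j^{-1}$.
\item Any two steps of a bridge from $B$ to $B'$ are avoided by some run of $\lambda$ consecutive steps. If such a run is deleted, each outcome of the two remaining pieces is at most three times as likely as it is for independent free walks from $B$ and $B'$.
\end{enumerate}
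\end{lemma}
\begin{proof}
Suppose two starting sets differ by a transposition $(x\,y)$. Let the second walk be the image of the first under $(x\,y)$ until they meet, and let them agree afterwards. Before they meet, the first walk contains exactly one of $x,y$. After one more step it contains neither with probability
$$\frac{j-c}{j}\cdot\frac{|V|-2j+c}{|V|-j}\ge n^{-2}.$$
So after $\lambda$ or more steps the total variation distance is at most $\exp(-n)$. For arbitrary starting sets it is at most $n\exp(-n)\le2^{-n-1}$. The uniform distribution is stationary, so (i) follows.

Two steps leave three gaps of total length at least $4\lambda-2$, so the run exists. The ratio of probabilities in (ii) is a $\lambda$-step transition probability divided by a $4\lambda$-step one, and is at most $3$ by (i).
\end{proof}

\section{Tokens and Wires}\label{tokens}

Call $L\subseteq\Omega$ {\it admissible} if $m$ divides $|L|$ and, in case $\cF$ is regular, $L$ is regular.

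\begin{lemma}\label{absorber}
Let $R\subseteq\Omega$ with $\|R\|\le n^2$. There is a set $A\subseteq\Omega\setminus R$ with $\|A\|\le n^{O(t)}$ such that $A\cup L$ has an $\cF$-decomposition for every admissible $L\subseteq R$.
\end{lemma}

A {\it swap} at $u\in\Omega$ is a pair $(X,Y)$ with $X\subseteq u$, $Y\cap u=\varnothing$ and $1\le|X|=|Y|\le t$. It takes $u$ to $(u\setminus X)\cup Y$. Its {\it order} is $|X|$ and its {\it charge} is $\one_Y-\one_X\in\mathbb Z^n$. We write $(x,y)$ for $(\{x\},\{y\})$.

A {\it token} consists of a $k$-set, its {\it home}, and at most two vertex-disjoint swaps at that set. Swaps of different tokens are regarded as different objects. A {\it wire} joins a swap $(X,Y)$ of one token to a swap $(Y,X)$ of another, and each swap has at most one wire. We shall declare some swaps {\it active}, always including both ends of a wire or neither. The {\it position} of a token is obtained by applying its active swaps to its home.

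Steps 1--4 below build a system of tokens that can be moved onto $L$. Steps 5 and 6 turn each token into an edge of a copy of $\cF$. Moving this edge by a switch disturbs one other edge, and the purpose of a wire is to cancel two such disturbances.

\begin{proof}[Proof of Lemma \ref{absorber}]
Each step selects new $k$-sets by Lemma \ref{select}, where $Z$ consists of $R$ and all sets selected earlier. We take $K=n^{O(1)}$ in Steps 1 and 2, and $K=n^{O(t)}$, $\varepsilon=n^{O(t)}\rho$ in Steps 3--6. The selections do not depend on $L$. Along the way, we specify the active swaps for a given admissible $L\subseteq R$.

\medskip\noindent{\it Step 1: Nodes.}
Take a network with $m\lfloor|R|/m\rfloor$ sources whose sinks are the members of $R$. Represent the sources by the edges of $\lfloor|R|/m\rfloor$ copies of $\cF$. Represent an inner node of out-degree $d$ by a $k$-set with $d$ vertex-disjoint swaps of order one. We also select the $d$ sets to which these swaps lead. They are the {\it exits} of the node, one for each arc leaving it.

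Take each copy, and each inner node with its exits, to be the image of a fixed configuration under a uniformly random permutation. By \eqref{size}, these sequences are $2\rho$-diffuse. Their load is a constant $O(n|R|/N)$, which has norm $n^{O(1)}$. So Lemma \ref{select} applies.

\medskip\noindent{\it Step 2: Arcs.}
For each arc, take a bridge of the $([n],k,k-t)$-walk from its source or exit to its head. We select the interior sets of these bridges. In a free walk each set is, given the earlier ones, uniform on a sphere of size $D_t\ge n^{t-1}$. It is also $0$-anchored at the start. By Lemmas \ref{walk}(ii) and \ref{anchor}(ii), the interiors of the bridges are $6n^{1-t}$-diffuse, and their load has norm $n^{O(1)}$. Since $t$ is large, Lemma \ref{select} applies.

Put a token at each inner node, with the swaps from Step 1. Put a token at every set of a bridge except the last, with the swap leading to the next set. Call all these swaps {\it primary}.

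Given $L$, let $P$ be the union of $|L|/m$ of the copies from Step 1. Link $P$ to $L$ by node-disjoint paths, and activate the primary swaps along them. Each token on a path advances by one set. So the positions are distinct, $P$ is vacated, $L$ is filled, and all other homes remain occupied. The active primary swaps have total charge
\begin{equation}\label{charge}
\sum_{u\in L}\one_u-\sum_{u\in P}\one_u.
\end{equation}
If $\cF$ is regular, this is zero, because $L$ and $P$ are regular and equal in size.

\medskip\noindent{\it Step 3: Cycles.}
For each primary swap $(X,Y)$, let $T=X\cup Y\cup\{1\}$. The transpositions $(1\,x)$ with $x\in T\setminus\{1\}$ generate all permutations of $T$. So there are distinct subsets $X=S_0,S_1,\dots,S_l=Y$ of $T$, each obtained from the previous one by a swap of the form $(1,x)$ or $(x,1)$. Here $l<2^{2t+1}\le n$. Let $B$ be a uniformly random $(k-|X|)$-subset of $[n]\setminus T$. For $i<l$, put a token at $B\cup S_i$ with the swap leading to $B\cup S_{i+1}$, and call this swap {\it secondary}. Put a token at $B\cup Y$ with the swap $(Y,X)$, and wire this swap to the primary swap.

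The set $B\cup S_i$ is uniform among the $k$-sets meeting $T$ in $S_i$, which form a proportion at least $n^{-2t-1}$ of $\Omega$. By \eqref{size}, there are at most $n^{O(1)}\rho N$ entries in all, the sequences are $n^{O(t)}\rho$-diffuse, and their load has norm $n^{O(t)}$. So Lemma \ref{select} applies.

If a primary swap is active, activate all swaps of its cycle. This permutes the tokens of the cycle among their homes. The total charge of the active secondary swaps is again \eqref{charge}.

\medskip\noindent{\it Step 4: Gates.}
If $\cF$ is not regular, we skip this step and leave the secondary swaps unwired. Otherwise, for each vertex $x\ne1$, take a network whose sources are the secondary swaps $(1,x)$ and whose sinks are the secondary swaps $(x,1)$. Fix distinct $y,z\notin\{1,x\}$. For each inner node take a uniformly random $(k-2)$-set $B$ avoiding $1,x,y,z$, and put tokens at
$$B\cup\{1,y\},\quad B\cup\{1,z\},\quad B\cup\{x,y\},\quad B\cup\{x,z\}.$$
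Lemma \ref{select} applies exactly as in Step 3.

Give the first two tokens the swaps $(y,z)$ and $(z,y)$, joined by an {\it internal} wire. For each arc leaving the node, give a swap $(1,x)$ to a different one of the first two tokens. For each arc entering it, give a swap $(x,1)$ to a different one of the last two. Every arc now has a swap $(1,x)$ at its tail and a swap $(x,1)$ at its head, and we wire these together. Every swap is now wired.

Since coordinate $x$ of \eqref{charge} vanishes, equally many sources and sinks are active. Link them by node-disjoint paths, and activate the wires of the arcs used. Suppose a path enters a node at the token $B\cup\{x,q\}$ and leaves at the token $B\cup\{1,p\}$. If $p=q$, these two tokens trade places. If $p\ne q$, activate the internal wire too. Then three tokens move cyclically:
$$B\cup\{1,p\}\to B\cup\{x,q\}\to B\cup\{1,q\}\to B\cup\{1,p\}.$$

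Let $Q$ be the set of all homes, that is, of all sets selected so far. Whether or not $\cF$ is regular, we have shown that
\begin{equation}\label{positions}
\text{the positions of the tokens are distinct and form the set }(Q\setminus P)\cup L.
\end{equation}

\noindent{\it Step 5: Hosts.}
A switch yields switches of all smaller orders by passing to subsets. We do this without changing notation.

Consider a token with home $u$ whose swaps $(X_i',Y_i')$ are all wired. Let $\pi$ be a uniformly random permutation subject to $\pi e=u$ and, for each of these swaps, $\pi X_i=X_i'$ and $\pi Y_i=Y_i'$. Call $\pi\cF$ the {\it host} of the token, and call $B=\pi(f_i\setminus Y_i)$ the {\it port} of the swap $(X_i',Y_i')$. Thus $B\cup Y_i'$ is an edge of the host. We select the edges of the host other than $u$, and the set $B\cup X_i'$ for each swap. If the swap is active, we exchange $X_i'$ and $Y_i'$ in the host. This applies the swap to the edge $u$, replaces $B\cup Y_i'$ by $B\cup X_i'$, and changes no other edge. The two exchanges do not interfere, since they involve disjoint sets of vertices.

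Now consider a token with home $u$ and an unwired swap $(x',y')$. It has no other swap, and $\cF$ is not regular. By (H3), there are vertices $x,y$ separated by only one edge $e^*$, say with $x\in e^*$. Let the host be $\pi\cF$, where $\pi$ is uniform subject to $\pi e^*=u$, $\pi x=x'$ and $\pi y=y'$. We select its edges other than $u$. If the swap is active, we exchange $x'$ and $y'$ in the host, which changes only $u$.

In both cases the sets to be selected are $4t$-anchored at $u$. By Lemma \ref{basic}, they are distinct and far from $u$. By Lemma \ref{anchor}, Lemma \ref{select} applies.

\medskip\noindent{\it Step 6: Links.}
Consider a wire between a swap $(X,Y)$ with port $B$ and a swap $(Y,X)$ with port $B'$. Let $B=B_0,\dots,B_{4\lambda}=B'$ be a bridge of the $(V,j,c)$-walk with
$$V=[n]\setminus(X\cup Y),\qquad j=k-|X|,\qquad c=|e\cap f_1|.$$
Here $c<j$ by Lemma \ref{basic}, and $2j<|V|$ as $2k<n$. For each step $i$, independently take a uniformly random permutation $\pi_i$ subject to
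$$\pi_iX_1=X,\qquad\pi_iY_1=Y,\qquad\pi_ie=B_{i-1}\cup X,\qquad\pi_if_1=B_i\cup Y.$$
The copies $\pi_i\cF$ are the {\it links} of the wire. We select $B_i\cup X$ and $B_i\cup Y$ for $0<i<4\lambda$, and $\pi_if$ for all $i$ and all $f\in\cF\setminus\{e,f_1\}$.

To check the hypotheses of Lemma \ref{select}, first perform this construction along a free walk from $B$. Given the earlier steps, $\pi_i$ is then uniform subject to the first three conditions alone. Step $i$ creates the sets $B_i\cup X$, $B_i\cup Y$ and $\pi_if$. They are distinct and far from $B_{i-1}\cup X$, and given the earlier steps they are $2t$-anchored at that set. So Lemma \ref{anchor}(i) bounds the probability that one of them lies in a given set, or equals a set created earlier. Unconditionally, they are $2t$-anchored at $B\cup X$. The same holds for a free walk from $B'$, with the roles of $(e,X)$ and $(f_1,Y)$ interchanged. Both $B\cup X$ and $B'\cup Y$ were selected in Step 5, and they serve only this wire. By Lemmas \ref{walk}(ii) and \ref{anchor}, the sequences given by the bridges are $6n^{2t}\rho$-diffuse, and their load has norm $n^{O(t)}$.

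If the wire is inactive, the two hosts contain $B_0\cup Y$ and $B_{4\lambda}\cup X$, and link $i$ contains $B_{i-1}\cup X$ and $B_i\cup Y$. So each of $B_i\cup X$ and $B_i\cup Y$, $0\le i\le4\lambda$, is covered exactly once. If the wire is active, we exchange $X$ and $Y$ in every link, as we did in the two hosts. The same sets are again covered exactly once.

\medskip
Let $A$ consist of all selected sets, so that $\|A\|\le n^{O(t)}$. The hosts and links cover each member of $A\setminus Q$ exactly once, and their remaining edges are the positions of the tokens. By \eqref{positions}, they decompose $(A\setminus P)\cup L$. Adding the copies that form $P$ completes the proof.
\end{proof}

\section{Fractional and Partial Decompositions}\label{packings}

For $\mu:\cW\to\mathbb R$, let $\partial\mu(u)=\sum_{W\ni u}\mu(W)$. If $\cF$ is regular, call $\psi:\Omega\to\mathbb R$ {\it balanced} when $\sum_{u\ni x}\psi(u)$ is the same for all vertices $x$. If $\cF$ is not regular, call every $\psi$ balanced. Constants and all functions $\partial\mu$ are balanced. For wreaths, Petr and Turek \cite{PT} determined the kernel of the adjoint of $\partial$, and hence the image of $\partial$. We need a quantitative statement.

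\begin{lemma}\label{inverse}
If $\psi$ is balanced and $|\psi|\le1$, then $\psi=\partial\mu$ for some $\mu$ with $|\mu|\le n^8w$.
\end{lemma}
\begin{proof}
Let $\psi_0$ be $\psi$ minus its mean, so $|\psi_0|\le2$. Since $\partial w=1$, it suffices to show that $\psi_0$ lies in the compact convex set $\{\partial\mu:|\mu|\le16\lambda^2mw\}$. Fix $g:\Omega\to\mathbb R$, and let $\theta$ be the average of $|g(W)|$ over $W\in\cW$. The largest inner product of $g$ with a member of this set is $16\lambda^2N\theta$. By the separating hyperplane theorem, it suffices to show that
\begin{equation}\label{dual}
\sum_u\psi_0(u)g(u)\le16\lambda^2N\theta.
\end{equation}

Let $x,y$ be distinct uniformly random vertices, let $B$ be a uniformly random $(k-1)$-set avoiding them, and let $g_{xy}(B)=g(B\cup\{y\})-g(B\cup\{x\})$. We claim that there are reals $\gamma_1,\dots,\gamma_n$, all zero if $\cF$ is not regular, such that
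\begin{equation}\label{gradient}
\E\,|g_{xy}(B)-\gamma_y+\gamma_x|\le4\lambda\theta.
\end{equation}
For a uniformly random permutation $\pi$ and a fixed transposition $\tau$, we have $\E|g(\pi\tau\cF)-g(\pi\cF)|\le2\theta$. If $\cF$ is not regular, let $\tau$ exchange the two vertices in (H3). This gives $\E|g_{xy}(B)|\le2\theta$.

If $\cF$ is regular, let $\tau$ exchange a vertex of $X_1$ with one of $Y_1$. This gives $\E|g_{xy}(B)-g_{xy}(B')|\le2\theta$, where $B'$ is one step from $B$ in the $([n]\setminus\{x,y\},k-1,|e\cap f_1|)$-walk. If $B'$ is $\lambda$ steps from $B$, the bound becomes $2\lambda\theta$. By Lemma \ref{walk}(i), it becomes $4\lambda\theta$ if $B'$ is uniform and independent of $B$, given $x,y$. The mean of $g_{xy}(B')$ over $B'$ is $\gamma_y-\gamma_x$, where $\gamma_x=\binom{n-2}{k-1}^{-1}\sum_{u\ni x}g(u)$. So \eqref{gradient} follows by convexity.

Let $g'(u)=g(u)-\sum_{x\in u}\gamma_x$. By \eqref{gradient}, one step of the $([n],k,k-1)$-walk from a uniform start changes $g'$ by at most $4\lambda\theta$ on average. The argument just used shows that $g'$ differs from its mean by at most $8\lambda^2\theta$ on average. Since $\psi_0$ is orthogonal to the constants and to $g-g'$, we obtain \eqref{dual}.
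\end{proof}

\begin{lemma}\label{boost}
Let $U=\Omega\setminus Z$, where $4n^9\rho\|Z\|\le1$ and $\one_U$ is balanced. Then $\partial\mu=\one_U$ for some $\mu$ with $0\le\mu\le2w$ that is supported on the copies inside $U$.
\end{lemma}
\begin{proof}
By Lemmas \ref{basic} and \ref{anchor}(i), the copies that contain a given $v\in U$ and meet $Z$ have total weight at most $2m\rho\|Z\|\le n^{-8}/2$. Start with weight $w$ on each copy inside $U$. The error $\psi=\one_U-\partial\mu$ is balanced, supported on $U$, and at most $n^{-8}/2$ in absolute value. By Lemma \ref{inverse}, $\psi=\partial\nu$ with $|\nu|\le n^8w\max|\psi|$. Add to $\mu$ the restriction of $\nu$ to the copies inside $U$. The new error is balanced and supported on $U$, and its maximum absolute value is at most half the old one. Repeat this indefinitely. The errors tend to zero, and each weight changes by at most $w/2+w/4+\dots=w$ in total.
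\end{proof}

\begin{lemma}\label{moments}
Let $\rho^2/2\le p\le1$, and let $U$ be a random subset of $\Omega$ with $\PP(S\subseteq U)\le2p^{|S|}$ whenever $|S|\le n^3$. For distinct $u,v\in\Omega$, let
$$H_{uv}=wp^{1-m}\,\big|\{W\in\cW:\ u,v\in W,\ W\setminus\{u,v\}\subseteq U\}\big|.$$
With probability at least $1-2^{-n^2/2}$, we have $H_{uv}\le4/(\kappa p)$ for all $u\ne v$, and $\sum_{v\neq u}H_{uv}\le4m/p$ for all $u$.
\end{lemma}
\begin{proof}
For $S,T\subseteq\Omega$ with $S\ne\varnothing$ and $|T|\le n^3$, Lemma \ref{basic} gives
$$\sum_{W\supseteq S}wp^{-|(W\setminus S)\cap T|}\le\sum_{J\subseteq T\setminus S}w[S\cup J]\,p^{-|J|}\le\kappa^{1-|S|}\Big(1+\frac1{\kappa p}\Big)^{n^3}\le2\kappa^{1-|S|}.$$
Let $h=n^2$ and $S=\{u,v\}$. Writing $T_i=\bigcup_{l<i}(W_l\setminus S)$, we have
$$\E H_{uv}^h\le2\sum_{W_1,\dots,W_h\supseteq S}\ \prod_{i=1}^hwp^{-1-|(W_i\setminus S)\cap T_i|}\le2\Big(\frac2{\kappa p}\Big)^h,$$
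by summing over $W_h,\dots,W_1$ in this order. The same calculation with $S=\{u\}$, allowing at most $m$ choices of $v$ in each $W_i$, gives $\E(\sum_vH_{uv})^h\le2(2m/p)^h$. By Markov's inequality, each of the $N^2$ claimed bounds fails with probability at most $2^{1-h}$.
\end{proof}

\begin{lemma}\label{reserve}
There is $R_0\subseteq\Omega$ with $\|R_0\|\le n$ and the following properties. For each $v\in\Omega\setminus R_0$, the set $\cW_v$ of copies $W$ with $W\setminus R_0=\{v\}$ is non-empty. For $u\in R_0$, the proportion $\sigma_u(v)$ of members of $\cW_v$ that contain $u$ satisfies $\sigma_u(v)\le\rho$ and $\sum_v\sigma_u(v)\le8n/\rho$.
\end{lemma}
\begin{proof}
Put each $k$-set in $R_0$ independently with probability $\rho$. By (P1), $\|R_0\|\le n$ with probability $1-o(1)$. For $v\in\Omega$, the number of copies $W\ni v$ with $W\setminus\{v\}\subseteq R_0$ has mean $M=\rho^{m-1}/w$. By Lemma \ref{basic}, the quantity $\Delta$ in (P3) satisfies
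$$\Delta\le M^2\sum_{j\ge1}\binom{m-1}j(\kappa\rho)^{-j}\le2m\rho^6M^2.$$
So with probability $1-o(1)$ this number is at least $M/2$ for every $v$. In that case $\sigma_u(v)\le2H_{uv}$, and Lemma \ref{moments} with $U=R_0$ and $p=\rho$ gives the remaining bounds.
\end{proof}

\begin{lemma}\label{nibble}
Let $U$ be as in Lemma \ref{boost}. Suppose we are given at most $N$ functions $\sigma:U\to[0,\rho]$, each with $\sigma(U)\le8n/\rho$. Then $U$ contains disjoint copies of $\cF$ such that the set $U'$ of uncovered members of $U$ satisfies $\sigma(U')\le1/(10n)$ for each given $\sigma$.
\end{lemma}
\begin{proof}
Take $\mu$ from Lemma \ref{boost}. Let $\delta=\rho^2$, $\eta=16\rho^5$ and $p_i=(1-1/N)^i$. Let $i^*$ be the least $i$ with $p_i\le\delta$. Then $p_{i^*}\ge\delta/2$, $i^*\le nN$ and $1/N\le\eta$. We construct random sets $U=U_0\supseteq U_1\supseteq\cdots$. Put
$$d_i(v)=p_i^{1-m}\sum_{W\ni v,\ W\setminus\{v\}\subseteq U_i}\mu(W),\qquad d_i(u,v)=p_i^{1-m}\sum_{u,v\in W\subseteq U_i}\mu(W).$$
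Call $U_i$ {\it good} if $|d_i(v)-1|\le\delta$ for all $v\in U_i$, and $d_i(u,v)\le\eta$ for all distinct $u,v\in U_i$. The set $U_0$ is good. We stop if $U_i$ is not good or $i=i^*$. Otherwise we obtain $U_{i+1}$ by making at most one of the following moves.
\begin{itemize}
\item Remove a copy $W\subseteq U_i$, with probability $(1-\delta)p_i^{1-m}\mu(W)/N$.
\item Discard a single $v\in U_i$, with probability $(1-(1-\delta)d_i(v))/N\in[0,2\delta/N]$.
\end{itemize}
The moves involving a given $v\in U_i$ have total probability exactly $1/N$. In particular, all the probabilities sum to at most $1$.

Let $S\subseteq U_i$ with $|S|\le n^3$. By inclusion and exclusion, the conditional probability that $S\subseteq U_{i+1}$ lies between $1-|S|/N$ and $1-|S|/N+|S|^2\eta/(2N)$. So does $(1-1/N)^{|S|}$. Hence this probability is
\begin{equation}\label{survive}
(1-1/N)^{|S|}\big(1\pm|S|^2\eta/N\big).
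\end{equation}
Regard $U_i$ as empty if the process stops before time $i$. Since $n^7\eta$ is small, \eqref{survive} gives
\begin{equation}\label{spread}
\PP(S\subseteq U_i)\le2p_i^{|S|}\qquad\text{for }|S|\le n^3\text{ and }i\le i^*.
\end{equation}
By Lemma \ref{moments}, with probability $1-o(1)$ we have $d_i(u,v)\le8/(\kappa p_i)\le\eta$ for all $i$ and all $u\ne v$.

Now fix $v$, and consider the steps taken from sets $U_i$ that contain $v$. In such a step,
$$d_{i+1}(v)=(1-1/N)^{1-m}(d_i(v)-\xi),$$
where $\xi$ is the contribution to $d_i(v)$ of the terms lost. We have $0\le\xi\le m\eta$, and $\xi$ has conditional mean at most $2m/N$. So the increment of $d_i(v)$ has absolute value at most $4m/N+\xi\le5m\eta$, and conditional second moment at most $30m^2\eta/N$. By \eqref{survive}, its conditional mean has absolute value at most $2m^2\eta/N$. Over all steps, the means contribute at most $2n^3\eta\le\delta/2$, and the variances sum to at most $30n^3\eta$. By (P2), these steps move $d_i(v)$ by more than $\delta$ with probability at most $2\exp(-\delta^2/(250n^3\eta))\le\exp(-n^2)$. A union bound over $v$ shows that the process reaches time $i^*$ with probability $1-o(1)$.

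The set $U'$ consists of $U_{i^*}$ and the discarded sets. Fix $\sigma$. The conditional means of the contributions of the discarded sets to $\sigma(U')$ sum to at most $2n\delta\sigma(U)\le16n^2\rho$. By (P1), these sets contribute at most $33n^2\rho$, except with probability $\exp(-n^2)$. Next let $h=n^2$. Expanding the power and using \eqref{spread}, we obtain
$$\E\,\sigma(U_{i^*})^h\le2\big(\delta\sigma(U)+h\rho\big)^h\le2(2n^2\rho)^h,$$
where the term $h\rho$ accounts for repeated sets. So $\sigma(U_{i^*})\le4n^2\rho$, except with probability $2^{1-h}$. Since $37n^2\rho\le1/(10n)$, a union bound over $\sigma$ completes the proof.
\end{proof}

\section{Baranyai's Theorem for Wreaths}\label{wreaths}

In this section we assume Theorem \ref{main}, and take $s_0$ large in terms of $t$, $C$ and $n_0$. The following observation is used to check (H1).

\begin{lemma}\label{atoms}
Let $B$ be a set of vertices containing $q\ge2$ vertices, any two of which are separated by one of $f_1,\dots,f_j$. Then $(f_1\cap B,\dots,f_j\cap B)$ has at least $|B|^{q/4}$ images under the permutations of $B$.
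\end{lemma}
\begin{proof}
Let $b=|B|$. The number of images is a multinomial coefficient with at least $q$ non-zero parts, so it is at least $b(b-1)\cdots(b-q+2)$. The geometric mean of these $q-1\ge q/2$ factors is at least $(b!)^{1/b}\ge\sqrt b$.
\end{proof}

\begin{theorem}\label{cycles}
Let $s\ge s_0$ divide $n$, and suppose $|n-2k|\ge s/2$. Then $K_n^k$ has a $\cC(n,k,s)$-decomposition if and only if $n/s$ divides $\binom nk$.
\end{theorem}
\begin{proof}
Necessity is clear. Let $m=n/s$. Complementing every edge turns $\cC(n,k,s)$ into a copy of $\cC(n,n-k,s)$, so we may assume $n-2k\ge s/2$. Baranyai \cite{Bar} proved that $K_n^k$ can be partitioned into hypergraphs of any prescribed sizes with sum $\binom nk$, in each of which the degrees differ by at most one. If $k\le s$, such parts of size $m$ are matchings, and so is $\cC(n,k,s)$. So assume $k>s$, which gives $m\ge3$. We verify (H1)--(H3).

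Split $\mathbb Z_n$ into the $s$ residue classes modulo $s$. For $0\le b<s$, give the vertex $b+is$ the {\it label} $i\in\mathbb Z_m$. The edge $e_i$ meets class $b$ in the arc of labels $i,\dots,i+r_b-1$, where $r_b=\lceil(k-b)/s\rceil$. Each $r_b$ equals $r'$ or $r'+1$, where $r'=\lfloor k/s\rfloor<m/2$. If $r'+1\ge m/2$, then $r_b=r'$ for $(r'+1)s-k\ge n/2-k\ge s/4$ classes. So in all cases there is an $r$ with $1\le r<m/2$ such that $r_b=r$ for at least $s/4$ classes. Call these classes {\it chosen}.

For (H1), we may assume that $f_0=e_0$ and $j\geq1$. In a chosen class, let $B$ be the set of vertices outside $e_0$, so that $|B|=m-r\ge\sqrt m$. The arc of each of $f_1,\dots,f_j$ has its first or its last vertex in $B$. By symmetry, assume that at least $j/2$ of them have their first vertex in $B$. Since $2r<m$, the first vertices of two different arcs are separated by one of these two arcs. Also, $f_1$ separates two vertices of $B$, as $|B|>r$. So Lemma \ref{atoms} applies with $q\ge\max\{2,j/2\}$, and gives at least $m^{j/16}$ images. Permuting within the chosen classes independently gives at least $m^{sj/64}$ images. This is at least $(ms)^{Cj}$, since $m\ge3$ and $s\ge s_0$.

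For (H2), take $2t$ chosen classes. In the first $t$ of them, the vertices labeled $r-1$ and those labeled $r$ form an $(e_0,e_r)$-switch. In the other $t$, the vertices labeled $0$ and those labeled $-1$ form an $(e_0,e_{-r})$-switch. The edges $e_0,e_r,e_{-r}$ are distinct because $0<2r<m$.

For (H3), if $s\mid k$ then $\cC(n,k,s)$ is regular. Otherwise no edge begins at the vertex $k$, so $e_0$ is the only edge separating $k-1$ and $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wreath}]
Let $s=\gcd(n,k)$. If $n=2k$, the wreaths are the pairs of complementary $k$-sets, and they partition $K_n^k$. Otherwise $|n-2k|\ge s$. Since $k\binom nk=n\binom{n-1}{k-1}$, the number $n/s$ divides $\binom nk$, and Theorem \ref{cycles} applies.
\end{proof}

K\"uhn and Osthus \cite[Section 5.3]{KO} conjectured that, for large $n$, the divisibility conditions suffice for a decomposition of $K_n^k$ into Hamilton $\ell$-cycles. For $k-\ell\ge s_0$, Theorem \ref{cycles} proves this, and it excludes at most one value of $n$.

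\section{Proof of Theorem \ref{main}}\label{proof}

The divisibility condition is clearly necessary. Suppose that $m$ divides $N$.

Take $R_0$ from Lemma \ref{reserve}, and let $R$ be the union of its images under the $n$ cyclic shifts of $[n]$. Then $R$ is regular and $\|R\|\le n^2$. Take $A$ from Lemma \ref{absorber}. The empty set is admissible, so $A$ itself has an $\cF$-decomposition. Hence the indicator function of $U=\Omega\setminus(R\cup A)$ is balanced. As $\|R\cup A\|\le n^{O(t)}$, the set $U$ satisfies the hypotheses of Lemma \ref{boost}.

Apply Lemma \ref{nibble} to the restrictions to $U$ of the functions $\sigma_u$, $u\in R_0$. We obtain an $\cF$-decomposition of $U\setminus U'$, where $\sigma_u(U')\le1/(10n)$ for all $u\in R_0$.

For each $v\in U'$, independently choose a uniformly random $W_v\in\cW_v$. Two of these copies can meet only in $R_0$. So for each $v$,
$$\sum_{v'\in U'\setminus\{v\}}\PP(W_v\cap W_{v'}\ne\varnothing)\le\sum_{u\in R_0}\sigma_u(v)\,\sigma_u(U')\le\frac{m-1}{10n}\le\frac1{10}.$$
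The event $W_v\cap W_{v'}\ne\varnothing$ is mutually independent of all such events that involve neither $v$ nor $v'$. By (P4), the copies $W_v$ can be chosen pairwise disjoint.

We now have disjoint copies of $\cF$ that cover all of $U$ and part of $R$. Let $L$ be the uncovered part of $R$. Since $A$ has an $\cF$-decomposition, so does $\Omega\setminus L$. As $\Omega$ is regular and $m$ divides $N$, it follows that $L$ is admissible. By Lemma \ref{absorber}, $A\cup L$ has an $\cF$-decomposition. Together with the copies already chosen, this decomposes $K_n^k$. \qed

\section{Connected Factors of Prescribed Shape}\label{shape}

We finish with hypergraphs in which every edge has many vertices of its own.

\begin{theorem}\label{private}
Let $n>2k$, and let $\cF\subseteq K_n^k$ have $m\ge3$ edges, each containing at least $s_0$ vertices of degree one. Suppose some vertex has degree zero or two. Then $K_n^k$ has an $\cF$-decomposition if and only if $m$ divides $\binom nk$.
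\end{theorem}
\begin{proof}
Clearly $m\le n$, and the vertices of degree one in any three edges give (H2). A vertex of degree zero and a vertex of degree one are separated by exactly one edge. So are a vertex of degree two and a vertex of degree one that lie in a common edge. This gives (H3).

For (H1), split $[n]\setminus f_0$ into $s_0$ parts of size $b$ or $b+1$, each containing a vertex of degree one from every edge other than $f_0$. Here $b=\lfloor(n-k)/s_0\rfloor\ge m-1\ge2$, and $n\le3s_0b$. For $j\ge1$, Lemma \ref{atoms} applies in each part with $q=\max\{2,j\}$. So there are at least $b^{s_0j/4}\ge(3s_0b)^{Cj}$ images. Now apply Theorem \ref{main}.
\end{proof}

\begin{corollary}
Let $k\ge s_0+2$ and $n>2k$. Then $K_n^k$ can be decomposed into loose Hamilton cycles if and only if $k-1$ divides $n$ and $n/(k-1)$ divides $\binom nk$.
\end{corollary}

If $(n-1)/(k-1)$ is an integer dividing $\binom nk$, then \cite[Theorem 5.1]{Bah26} decomposes $K_n^k$ into connected, almost regular parts with this number of edges. These parts are spanning trees of maximum degree at most two. When $n>2k$, Theorem \ref{private} allows all of them to be copies of any one such tree, provided that each of its edges has at least $s_0$ vertices of degree one.

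\end{document}
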